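\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{times}

\def\CX{{\mathbb C}}
\def\QX{{\mathbb Q}}
\def\ZX{{\mathbb Z}}
\def\FX{{\mathbb F}}
\def\calA{{\cal A}}
\def\calE{{\cal E}}
\def\calH{{\cal H}}
\def\calR{{\cal R}}
\DeclareMathOperator{\ord}{ord}

\newtheorem{theorem}{Theorem}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}

\begin{document}

\title{Nonlinear Mahler equations in two independent bases}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider power series with integer coefficients that occur as components of solutions of two systems
\[ Y(x)=F(x,Y(x^p)),\qquad Z(x)=G(x,Z(x^q)), \]
where $F$ and $G$ are polynomial maps over $\ZX$ of arbitrary dimension and degree, and $p,q$ are multiplicatively independent. We show that such a series is rational if one of $p,q$ is a prime power. This is a nonlinear version of Cobham's Theorem and of the conjecture of Loxton and van der Poorten. The theorem extends to implicit and rational systems, and it gives algebraic independence results. It rests on a local-global principle that holds for all pairs of independent bases and for arbitrary algebraic Mahler equations: a common solution that is meromorphic in the unit disk at every place is rational as soon as it is rational modulo every power of a single prime.
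\end{abstract}

\section{Introduction}

In \cite{AB}, Adamczewski and Bell proved a conjecture of Loxton and van der Poorten: a power series that satisfies linear Mahler equations in two multiplicatively independent bases $p$ and $q$ is a rational function. This contains Cobham's Theorem on automatic sets \cite{Cob} and Bell's extension of it to regular sequences \cite{Bell}. Sch\"afke and Singer \cite{SS} gave a second proof, by reducing consistent pairs of linear systems to constant ones.

The equations introduced by Mahler \cite{Mah} are in general not linear, and it is natural to ask what happens for equations
\begin{equation}\label{alg}
P\bigl(x,f(x),f(x^k),\ldots,f(x^{k^m})\bigr)=0
\end{equation}
with an arbitrary polynomial $P$. Some restriction is needed, since the modular invariant $j$ satisfies such an equation in every base $k$. Transcendental common solutions have been excluded when
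\begin{itemize}
\item both equations are of the first order and of the form $f(x^k)=Q(x,f(x))$ with $Q$ a polynomial (Zannier \cite{Za}),
\item one equation is $f(x^p)=Q(x,f(x))$ with $Q$ a non-exceptional polynomial in $f$, and the other is arbitrary (Medvedev, Nguyen and Scanlon \cite{MNS}),
\item one equation is linear and the other is arbitrary (Adamczewski, Dreyfus, Hardouin and Wibmer \cite{ADHW}).
\end{itemize}
In each of these results, one of the equations is either linear or of the first order. The proofs depend on this, through the Galois theory of linear equations or the theory of polynomials in one variable. In the present work both equations may be nonlinear, of any order and of any degree. The simplest form of our main result (Theorem~\ref{main}) is the following.\\

\noindent{\bf Theorem.} {\it Let $p$ and $q$ be multiplicatively independent, and let one of them be a prime power. Suppose that $f$ is a component of $Y\in\ZX[[x]]^d$ and also of $Z\in\ZX[[x]]^{e}$, where
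\begin{equation}\label{poly}
Y(x)=F(x,Y(x^p)),\qquad Z(x)=G(x,Z(x^q)),
\end{equation}
and $F,G$ are polynomial maps with integer coefficients. Then $f$ is rational.}\\

Two ideas lie behind the proof. The first is that a nonlinear equation behaves like a linear one on terms that are divisible by a high power of a prime $\ell$. The second is that the two linear equations obtained in this way prescribe incompatible rates of growth for the poles of the $\ell$-adic digits of $f$.

Let us describe the argument for $p=\ell=2$ and $q=3$. Modulo $2$, the substitution $x\mapsto x^2$ is the Frobenius map. The first system in (\ref{poly}) therefore shows that $f$ is congruent to an algebraic function modulo each power of $2$ (Lemma~\ref{frob}). The second system provides the curves on which these functions live with self-maps of degree $3$, and the Riemann--Hurwitz formula shows that the functions are rational (Lemma~\ref{curve}).

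This is far from implying that $f$ is rational. The series $\sum 2^jx^{3^j}$ satisfies a $3$-Mahler equation and is a polynomial modulo each $2^j$. We must bound the size $D_j$ of the poles of $f$ modulo $2^{j+1}$. If $D_j$ grows like $e^{\rho j}$ with $\rho>0$, we linearize the two equations at well chosen levels $j$. We find that $\log2$ and $\log3$ are both rational multiples of $\rho$, which is absurd. Hence $\rho=0$, and a second argument improves this to $D_j=O(j)$ (Proposition~\ref{growth}). Certain determinants formed from the coefficients of $f$ are then divisible by very high powers of $2$. Since $f$ converges in the unit disk, they are too small for this unless $f$ is rational (Proposition~\ref{crit}).

Several of the tools are classical. Reduction modulo primes is used for linear equations in \cite{Bell} and \cite{AB}, and the link between the Frobenius map and automata is due to Christol (see \cite{AS}). Poles of Witt vectors are measured as in the theory of overconvergence \cite{CC,Ked}. The special levels $j$ are the P\'olya peaks of value distribution theory \cite{Ed}. The determinant argument is a variant of the rationality criterion of Borel and Dwork \cite{Dw}.

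The paper is arranged as follows. Section~\ref{Sec2} treats arbitrary equations (\ref{alg}) in arbitrary independent bases. Theorem~\ref{lg} states that rationality can be tested modulo the powers of one prime. Section~\ref{Sec3} proves the main result, Theorem~\ref{main}. There the $p$-system may be implicit, and the $q$-system may be rational or may express $Y(x^q)$ in terms of $Y(x)$. We deduce a version of Cobham's Theorem in which finitely generated rings replace the finite sets of the theory of automata (Corollary~\ref{cobham}). We also deduce the algebraic independence of solutions in different bases (Corollary~\ref{indep}).

We do not classify all common solutions of two equations (\ref{alg}). Theorem~\ref{main} requires a base that is a power of a prime $\ell$, and integrality at $\ell$, so it does not contain the results listed above. When neither base is a prime power, we prove the rationality of $f$ in (\ref{poly}) only under an additional congruence condition (Corollary~\ref{allbases}).

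\section{Rationality modulo the powers of a prime}\label{Sec2}

We write $\sigma_nf(x)=f(x^n)$. A series $f\in\QX[[x]]$ is {\it algebraically $k$-Mahler}, $k\geq2$, if it satisfies (\ref{alg}) for some nonzero $P\in\ZX[x,y_0,\ldots,y_m]$. For a place $v$ of $\QX$, the {\it radius of meromorphy} $R_v(f)$ is the supremum of the $r$ for which some $Q\in\QX_v[x]$ with $Q(0)=1$ makes $Qf$ converge for $|x|_v\le r$.

Let $\ell$ be a prime. We call $f$ {\it $\ell$-adically rational} if $f\in\ZX_{(\ell)}[[x]]$ and if, for each $j$, there are $A,B\in\ZX[x]$ with
\[ B\not\equiv0 \pmod\ell,\qquad Bf\equiv A\pmod{\ell^j}. \]
This holds if the coefficients of $f$ are eventually periodic modulo each $\ell^j$.

We begin with some elementary facts. Convergence results of this kind are known (see \cite{Bez}), but we need them at every place.

\begin{lemma}\label{elem}
Let $\sigma=\sigma_k$.
\begin{enumerate}
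\item If $f$ is algebraically $k$-Mahler, then $P$ in (\ref{alg}) can be chosen such that the series
\[ b_i=\frac{\partial P}{\partial y_i}(x,f,\sigma f,\ldots,\sigma^mf) \]
satisfy $b_0\neq0$ and $b_m\neq0$. Moreover $f\in\ZX[1/N][[x]]$ for some $N$, and $R_v(f)>0$ for all $v$.
\item If $Y\in\QX[[x]]^d$ has its components in $\QX(x,\sigma Y)$, then each of them is algebraically $k$-Mahler and has $R_v\geq1$ for all $v$.
\end{enumerate}
\end{lemma}

\begin{proof}
1. Choose $m$ minimal, and then $P$ of minimal degree in the $y_i$. Then $y_m$ occurs in $P$. So does $y_0$. Otherwise write $P=\sum_{r<k}x^rP_r(x^k,y_1,\ldots,y_m)$; each $P_r$ vanishes at $(x,f,\ldots,\sigma^{m-1}f)$, contrary to the choice of $m$. By the minimality of the degree, $b_0$ and $b_m$ are nonzero.

Let $e$ be the order of $b_0$ at $0$, let $f_0$ be the truncation of $f$ modulo $x^{2e+2}$, and put $f=f_0+x^{e+1}z$. After division by a constant multiple of $x^{2e+1}$, equation (\ref{alg}) becomes
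\[ z=x\,G(x,z,\sigma z,\ldots,\sigma^mz) \]
with a polynomial $G$ over $\QX$. This determines the coefficients of $z$ recursively and gives the statement on denominators. At any place, the right hand side is a contraction of the unit ball of the bounded analytic functions on a small disk. Hence $z$ converges.

2. The vectors $Y,\sigma Y,\ldots,\sigma^dY$ have their components in $\QX(x,\sigma^dY)$, which has transcendence degree at most $d$ over $\QX(x)$. This gives the first assertion. If $Y$ is meromorphic for $|x|_v<r$, then by hypothesis it is meromorphic for $|x|_v<r^{1/k}$. The second assertion follows.
\end{proof}

The main result of this section is the following local-global principle.

\begin{theorem}\label{lg}
Let $p,q\geq2$ be multiplicatively independent. Let $f\in\QX[[x]]$ be algebraically $p$-Mahler and algebraically $q$-Mahler, with $R_v(f)\geq1$ for all places $v$. If $f$ is $\ell$-adically rational for one prime $\ell$, then $f$ is rational.
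\end{theorem}

\noindent{\bf Remark:} The series $\sum\ell^jx^{p^j}$ shows that both equations are needed. The series $x\,j(x)=1+744x+\cdots$ shows that the congruences are needed. For $f\in\ZX[[x]]$, the condition on the radii concerns only the archimedean place.\\

Before proving the theorem, we give a consequence that holds in all bases. For $0\le r<k$, the {\it $k$-sections} are the operators $\Lambda_r$ defined by $f=\sum_{r<k}x^r\sigma_k(\Lambda_rf)$.

\begin{cor}\label{allbases}
Let $p,q\geq 2$ be multiplicatively independent. Let $f$ be a component of solutions with integer coefficients of both polynomial systems (\ref{poly}). Suppose that, modulo some prime $\ell$, the maps $F$ and $G$ have degree at most one in the unknowns. Then $f$ is rational.
\end{cor}

\begin{proof}
Let $F$ have degree at most $h$ in $x$ and at most $s$ in $Y$. Fix $j$, and let $M\subset(\ZX/\ell^j)[[x]]$ be the group generated by the series
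\[ \ell^ix^aY^\alpha,\qquad i<j,\quad |\alpha|\le1+si,\quad a\le h(1+sj). \]
It is finite. Substituting $Y=F(x,\sigma_pY)$ shows that it is stable under the $p$-sections. Thus the coefficients of $f$ modulo $\ell^j$ form a $p$-automatic sequence. In the same way they form a $q$-automatic sequence. By Cobham's Theorem \cite{Cob} they are eventually periodic. Now apply Lemma~\ref{elem} and Theorem~\ref{lg}.
\end{proof}

\subsection{Proof of Theorem~\ref{lg}: The poles of the digits}\label{digits}

Let $\calE$ be the $\ell$-adic completion of $\ZX_\ell[[x]][x^{-1}]$. It is a complete discrete valuation ring with uniformizer $\ell$ and residue field $\FX_\ell((x))$. Let $\calR$ be the closure in $\calE$ of the local ring $\ZX[x]_{(\ell)}$. A series in $\ZX_{(\ell)}[[x]]$ is $\ell$-adically rational exactly when it lies in $\calR$.

Let $\kappa$ be the perfect closure of $\FX_\ell(x)$ and $W$ its ring of Witt vectors. Each $a\in W$ has a unique expansion
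\[ a=\sum_{t\geq0}\ell^t[a_t],\qquad a_t\in\kappa, \]
where $[\,\cdot\,]$ is the Teichm\"uller lift. We call the $a_t$ the {\it digits} of $a$. The operators $\sigma_n$ act on $\kappa$, and on $W$ digit by digit. Sending $x$ to $[x]$ embeds $\calR$ in $W$. This embedding commutes with the $\sigma_n$ and induces the inclusion $\FX_\ell(x)\subset\kappa$.

For $c\in\kappa$ and a point $w$ of the projective line over $\overline{\FX}_\ell$, put $m_w(c)=\max(0,-\ord_wc)$. Each $w\in\overline{\FX}_\ell^{\,*}$ is a root of unity, of order $N(w)$ say. We measure poles in two ways:
\[ \|c\|_\infty=m_\infty(c),\qquad \|c\|_*=\max_{w\in\overline{\FX}_\ell^{\,*}}N(w)^3\,m_w(c). \]
There are at most $N$ points of order $N$, and $\sum N^{-2}<2$. Therefore
\begin{equation}\label{count}
\sum_{w\neq0}m_w(c)\le\|c\|_\infty+2\|c\|_*.
\end{equation}

Write $n=\ell^an'$ with $n'$ prime to $\ell$. At each $w\neq0,\infty$, the map $x\mapsto x^n$ has ramification index $\ell^a$. The largest order of an $n$-th root of $w$ is $n'N(w)$. Hence, for either of the two measures,
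\[ \|\sigma_nc\|=\chi(n)\|c\|, \]
where $\chi(n)=n$ for $\|\cdot\|_\infty$ and $\chi(n)=\ell^an'^3$ for $\|\cdot\|_*$. In both cases $\chi(p)$ and $\chi(q)$ are multiplicatively independent integers. For the rest of this subsection, $\|\cdot\|$ denotes either measure. We put
\[ D_j(a)=\max_{t\le j}\|a_t\|,\qquad a\in W, \]
and $D_j=0$ for $j<0$.

The $t$-th digit of $[c]+[c']$ is a polynomial in $c^{1/\ell^t}$ and $c'^{1/\ell^t}$ over $\FX_\ell$, homogeneous of degree one in $(c,c')$. Its measure is thus at most $\max(\|c\|,\|c'\|)$. It follows that a convergent sum $a=\sum_\alpha\ell^{t_\alpha}[c_\alpha]$ satisfies
\[ D_j(a)\le\max\{\|c_\alpha\| : t_\alpha\le j\}. \]
Elements of $\ZX_\ell$ have $D_j=0$. We obtain the rules
\begin{equation}\label{rules}
\begin{aligned}
D_j(a\pm b)&\le\max(D_j(a),D_j(b)), & D_j(\ell a)&=D_{j-1}(a),\\
D_j(ab)&\le\max_{t+t'\le j}(\|a_t\|+\|b_{t'}\|), & D_j(\sigma_na)&=\chi(n)D_j(a).
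\end{aligned}
\end{equation}
In the rule for products, only pairs of nonzero digits need be counted. In particular, a polynomial over $\ZX_\ell$ in finitely many Teichm\"uller lifts has $D_j$ bounded independently of $j$.

\begin{prop}\label{growth}
Let $p,q\geq2$ be multiplicatively independent. If $f$ is $\ell$-adically rational, algebraically $p$-Mahler and algebraically $q$-Mahler, then $D_j(f)=O(j)$.
\end{prop}

Write $D_j=D_j(f)$. Let $k$ be either of the bases, and put $\sigma=\sigma_k$ and $\chi=\chi(k)\geq2$. Choose $P$ as in Lemma~\ref{elem}. The equation holds in $\calR$, hence in $W$. Let $I$ be the set of $i$ with $b_i\neq0$. For $i\in I$ write $b_i=\ell^{v_i}u_i$ with a unit $u_i$. For $a\in W$ we abbreviate $P(x,a,\sigma a,\ldots,\sigma^ma)$ to $P(a)$. The next lemma expresses the linearization of the equation.

\begin{lemma}\label{lin}
There is a constant $C_0$ with the following property. For each $L\geq0$ there is a constant $C_L$ such that, for all $i\in I$ and all large $j$,
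\begin{equation}\label{key}
\chi^iD_j\le C_L+\max\Bigl(C_0D_{j-L-1},\ \max_{i'\in I\setminus\{i\}}\chi^{i'}D_{j+v_i-v_{i'}}\Bigr).
\end{equation}
\end{lemma}

\begin{proof}
Put $J=j-L$ and write $f=g+h$, where $g=\sum_{t<J}\ell^t[f_t]$ and $h\in\ell^JW$. Taylor's formula at $f$ gives
\[ P(g)\equiv-\sum_{i'\in I} b_{i'}\,\sigma^{i'}h\pmod{\ell^{2J}}. \]
Thus $P(g)\in\ell^JW$, and
\[ \ell^{v_i}\sigma^ih\equiv-u_i^{-1}P(g)-\sum_{i'\neq i}\ell^{v_{i'}}u_i^{-1}u_{i'}\,\sigma^{i'}h\pmod{\ell^{2J}}. \]
For large $j$ we have $j+v_i<2J$, so we may apply $D_{j+v_i}$ to both sides. The left hand side gives $\chi^iD_j(h)$.

On the right hand side, $P(g)$ and the $\sigma^{i'}h$ are divisible by $\ell^J$. Therefore the fixed elements $u_i^{-1}$ and $u_i^{-1}u_{i'}$ enter only through their digits of index at most $L+v_i$. They contribute a constant depending on $L$. All digits of $g$ have measure at most $D_{J-1}$. By (\ref{rules}),
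\[ D_t(P(g))\le C_0(D_{J-1}+1)\quad\mbox{for all }t, \]
where $C_0$ depends only on $P$ and $\chi$. We may take $C_0\geq\chi^m$. Finally, $D_t(h)\le D_t$ for all $t$, and $D_j=\max(D_{J-1},D_j(h))$. This proves (\ref{key}).
\end{proof}

\begin{lemma}\label{subexp}
The number $\rho=\limsup_j\,j^{-1}\log\max(D_j,1)$ is zero.
\end{lemma}

\begin{proof}
We first show that $\rho$ is finite. Let $i$ be the largest index in $I$ for which $v_i$ is minimal. Any other $i'\in I$ satisfies $i'<i$ or $v_{i'}>v_i$. So (\ref{key}) with $L=0$ gives
\[ \chi^iD_j\le C+\max(C_0D_{j-1},\chi^{i-1}D_j). \]
Hence $D_j\le C'(D_{j-1}+1)$ and $\rho<\infty$.

Suppose that $\rho>0$. Then $D_j\to\infty$. We claim that for each $\varepsilon>0$ there are arbitrarily large $j$ with
\begin{equation}\label{peak}
D_{j+t}\le D_j\,e^{\rho t+\varepsilon|t|}\qquad\mbox{for all }t\in\ZX.
\end{equation}
Put $\gamma(t)=\log\max(D_t,1)-\rho t$ for $t\geq0$. Then $\gamma(t)+\varepsilon t$ is unbounded above, while $\gamma(t)-\varepsilon t\to-\infty$. Choose a large $j_1$ at which $\gamma(t)+\varepsilon t$ exceeds all its earlier values. Let $j$ maximize $\gamma(t)-\varepsilon t$ over $t\geq j_1$. Then $\gamma(t)\le\gamma(j)+\varepsilon|t-j|$ for all $t\geq0$, which is (\ref{peak}).

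Since $\chi(p)$ and $\chi(q)$ are multiplicatively independent, their logarithms are not both rational multiples of $\rho$. Use a base $k$ for which $\log\chi\notin\QX\rho$. The numbers $\chi^ie^{-\rho v_i}$, $i\in I$, are then distinct. Let $i$ correspond to the largest of them. Dividing (\ref{key}) by $\chi^iD_j$ and using (\ref{peak}), we find
\[ 1\le\frac{C_L}{D_j}+\max\Bigl(C_0e^{-(\rho-\varepsilon)(L+1)},\ \max_{i'\neq i}\frac{\chi^{i'}e^{-\rho v_{i'}}}{\chi^ie^{-\rho v_i}}\,e^{\varepsilon|v_i-v_{i'}|}\Bigr). \]
For small $\varepsilon$ and large $L$, the maximum is less than $1$. Letting $j\to\infty$ through the values satisfying (\ref{peak}) gives a contradiction.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{growth}]
From here on one equation suffices. Put $c=v_m$ and $J=2c+2$. Write $f=g+h$ as in Lemma~\ref{lin}, but now with this fixed $J$.

Expand $P(g+h)=0$ as a polynomial in $h,\sigma h,\ldots,\sigma^mh$. Its coefficients are polynomials in finitely many Teichm\"uller lifts, so their digits have bounded measure. The coefficient of $\sigma^mh$ is congruent to $b_m$ modulo $\ell^J$. It therefore equals $\ell^c[u]+\ell^{c+1}b$, where $u\neq0$ and the digits of $b$ have bounded measure.

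We isolate the term $\ell^c[u]\sigma^mh$, multiply by $[u^{-1}]$ and apply $D_{j+c}$. With $H_t=D_t(\sigma^mh)$ we obtain, for all $j$,
\begin{equation}\label{rec}
H_j\le C+\max\bigl(H_{j-1},\ \chi^{-1}H_{j+c},\ H_{t_1}+\cdots+H_{t_r}\bigr).
\end{equation}
The first entry comes from $\ell^{c+1}b\,\sigma^mh$, the second from the other linear terms, and the third from the nonlinear terms. In the third entry the maximum is taken over $r\geq2$ and $t_1,\ldots,t_r\geq J$ with $t_1+\cdots+t_r\le j+c$.

Suppose that $H_t/(t-c-1)$ is unbounded for $t\geq J$. By Lemma~\ref{subexp}, for each $\varepsilon>0$ the sequence $e^{-\varepsilon t}H_t/(t-c-1)$, $t\geq J$, attains its maximum at some $j$. Put $\mu=H_j/(j-c-1)$. Both $\mu$ and $j$ tend to infinity as $\varepsilon\to0$. By the choice of $j$,
\[ H_t\le\mu(t-c-1)\quad(J\le t\le j),\qquad H_{j+c}\le e^{\varepsilon c}\mu(j-1). \]
For small $\varepsilon$, each entry of the maximum in (\ref{rec}) is at most $\mu(j-c-2)$. For the first this is clear, and for the second it follows from $\chi\geq2$. In the third, all the $t_i$ are at most $j$, so the sum is at most $\mu(j+c-2(c+1))$.

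Since $\mu(j-c-2)=H_j-\mu$, inequality (\ref{rec}) gives $\mu\le C$. This is a contradiction. Hence $H_j=O(j)$, and $D_j=O(j)$.
\end{proof}

\subsection{Proof of Theorem~\ref{lg}: A rationality criterion}

Let $D_j^\infty$ and $D_j^*$ denote $D_j$ for the two measures, and put
\[ \delta_j(f)=D_j^\infty(f)+2D_j^*(f). \]

\begin{prop}\label{crit}
Let $f\in\ZX[1/N][[x]]$ be $\ell$-adically rational, with $\ell\nmid N$ and $R_v(f)>0$ for all $v$. Then $f$ is rational in each of the following cases:
\begin{enumerate}
\item $\delta_j(f)=O(j)$ and $R_v(f)\geq1$ for all $v$;
\item $\delta_j(f)=o(j)$.
\end{enumerate}
\end{prop}

\begin{proof}
Suppose that $f$ is not rational and that $\delta_j(f)\le\mu j+C$ with $\mu>0$. Let $n\geq3$. The $2n$ series $x^i$ and $x^if$, $0\le i<n$, are linearly independent. Let $\nu_1<\cdots<\nu_{2n}$ be the orders at $0$ of the nonzero elements of their span. Let $\Delta\in\ZX[1/N]$ be the determinant of their coefficients in degrees $\nu_1,\ldots,\nu_{2n}$. It is not zero. We have $\nu_i=i-1$ for $i\le n$ and $\nu_i\geq i-1$ for all $i$. So $S=\sum_{i>n}(\nu_i-n)$ satisfies
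\[ S\geq n(n-1)/2,\qquad \sum_i\nu_i\le5S. \]

We first estimate $\Delta$ at $\ell$. Let $E=A+Bf\neq0$, where $A,B\in\ZX_\ell[x]$ have degree less than $n$. Let $\ell^j$ be the exact power of $\ell$ dividing $E$. The reduction $e$ of $E/\ell^j$ lies in $\FX_\ell(x)\cap\FX_\ell[[x]]$, and it is the $j$-th digit of $E$. By (\ref{count}) and (\ref{rules}), it has at most $n+\delta_j(f)$ poles. Hence
\[ \ord_0E\le\ord_0e\le n+\mu j+C. \]
The $\ZX_\ell$-module of all such $E$ has a basis $E_1,\ldots,E_{2n}$ with $\ord_0E_i=\nu_i$. Up to a unit, $\Delta$ is the product of the first nonzero coefficients of the $E_i$. Thus
\[ \log|\Delta|_\ell\le-\frac{S-Cn}{\mu}\log\ell. \]

Now let $v$ be archimedean or a divisor of $N$. Choose $0<r_v<\min(1,R_v(f))$ and $Q$ with $Q(0)=1$ such that $Qf$ converges for $|x|_v\le r_v$. Multiplying the $2n$ series by $Q$ does not change $\Delta$, because it preserves orders and first nonzero coefficients. Cauchy's inequalities then give
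\[ \log|\Delta|_v\le5S\log(1/r_v)+O(n\log n). \]
At the remaining places $|\Delta|_v\le1$. We apply the product formula, divide by $S$ and let $n\to\infty$. This yields
\[ \log\ell\le5\mu\sum_v\log(1/r_v), \]
where the sum is over the archimedean place and the divisors of $N$. In the first case the $r_v$ can be taken arbitrarily close to $1$. In the second case $\mu$ can be taken arbitrarily small. Either way we have a contradiction.
\end{proof}

Theorem~\ref{lg} follows from Lemma~\ref{elem}, Proposition~\ref{growth} applied to both measures, and the first case of Proposition~\ref{crit}. We may take $N$ prime to $\ell$ because $f\in\ZX_{(\ell)}[[x]]$.\hfill$\square$

\section{Rationality of solutions of nonlinear systems}\label{Sec3}

In this section $\ell$ is a prime, $p\geq2$ is a power of $\ell$, and $q\geq2$ is any integer that is not a power of $\ell$. All solutions considered have their coefficients in $\ZX_{(\ell)}$.

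In base $p$ we consider implicit systems
\begin{equation}\label{psys}
P(x,Z,\sigma_pZ)=0,\qquad P\in\ZX[x,U,V]^e,\quad U=(U_1,\ldots,U_e),\quad V=(V_1,\ldots,V_e).
\end{equation}
A solution $Z\in\ZX_{(\ell)}[[x]]^e$ is called {\it separable} if
\[ \det\frac{\partial P}{\partial U}(x,Z,\sigma_pZ)\not\equiv0\pmod\ell. \]
Every solution of a system $Z=F(x,\sigma_pZ)$ with $F$ polynomial over $\ZX$ is separable.

In base $q$ we consider solutions $Y\in\ZX_{(\ell)}[[x]]^d$ in two cases, descending and ascending. Here $F_0$ and the components of $F$ are polynomials over $\ZX$.
\begin{itemize}
\item[{\rm case D:}] $F_0(x,\sigma_qY)\,Y=F(x,\sigma_qY)$, with $F_0(x,\sigma_qY)\not\equiv0\pmod\ell$.
\item[{\rm case A:}] $\sigma_qY=F(x,Y)$.
\end{itemize}
No consistency between the two systems is assumed, and there is no condition on their degrees or dimensions.

\begin{theorem}\label{main}
Let $f$ be a component of a solution $Y$ in case D or case A. Let $Z$ be a separable solution of a system (\ref{psys}). If $f$ is algebraic over $\QX(x,Z)$, then $f$ is rational.
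\end{theorem}

The theorem stated in the Introduction is a special case. We give three further consequences before turning to the proof.

A sequence of integers is $k$-automatic if its generating series lies in a finite set that is stable under the $k$-sections. It is $k$-regular if the series lies in a finitely generated additive group with this property (see \cite{AS}). Let us call $f\in\ZX[[x]]$ {\it polynomially $k$-regular} if it lies in a finitely generated subring of $\ZX[[x]]$ that is stable under the $k$-sections. In terms of coefficients, this allows divide-and-conquer recurrences that involve convolution products.

\begin{cor}\label{cobham}
Let $k_1,k_2\geq2$ be multiplicatively independent, and let one of them be a prime power. A series in $\ZX[[x]]$ is both polynomially $k_1$-regular and polynomially $k_2$-regular if and only if it is a rational function whose poles are roots of unity.
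\end{cor}

\begin{proof}
Let $f$ be polynomially $k$-regular, and let $Y$ be a system of generators of the ring that includes $f$. Each $\Lambda_rY$ is a polynomial in $Y$, so $Y=F(x,\sigma_kY)$ with $F$ polynomial over $\ZX$. By Lemma~\ref{elem} the vector $Y$ converges near $0$, and by the equation it converges in the open unit disk.

If $f$ is polynomially regular in both bases, it is therefore rational by Theorem~\ref{main}. By Fatou's lemma the inverses of its poles are algebraic integers. They and their conjugates lie in the closed unit disk, so they are roots of unity by Kronecker's theorem.

Conversely, such a rational function has eventually quasi-polynomial coefficients. It is $k$-regular for every $k$, and the ring generated by a group stable under the sections, together with $x$, is again stable under them.
\end{proof}

\begin{cor}\label{indep}
Let $g\in\ZX[[x]]$ be polynomially $p$-regular, and let $f$ be a component of a solution in case D or case A. If neither series is rational, then $f$ and $g$ are algebraically independent over $\CX(x)$.
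\end{cor}

\begin{proof}
The series $g$ has integer coefficients and converges in the unit disk. By the P\'olya--Carlson theorem it is transcendental over $\QX(x)$. By Theorem~\ref{main}, $f$ is transcendental over $\QX(x,g)$. Algebraic independence over $\QX(x)$ implies algebraic independence over $\CX(x)$, since the coefficients are rational.
\end{proof}

For example, the power series defined by
\[ g(x)=1+x\,g(x^2)^2,\qquad f(x)=1+x\,f(x^6)^2 \]
are not rational, as one sees by comparing degrees. They are therefore algebraically independent.

\begin{cor}\label{kron}
Let $f$ be a component of a solution in case D or case A, and suppose that $f$ is not rational. If $f$ satisfies an equation (\ref{alg}) in base $p$ with $P\in\ZX[x,y_0,\ldots,y_m]$, then
\[ \frac{\partial P}{\partial y_0}(x,f,\sigma_pf,\ldots,\sigma_p^mf)\equiv0\pmod\ell. \]
\end{cor}

\begin{proof}
We may assume that $m\geq1$. The vector $Z=(f,\ldots,\sigma_p^{m-1}f)$ satisfies the system formed by the given equation and the equations $Z_{i+1}=\sigma_pZ_i$. The Jacobian determinant of this system is the series displayed. If it were nonzero modulo $\ell$, Theorem~\ref{main} would show that $f$ is rational.
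\end{proof}

\noindent{\bf Remark:} The modular equation of level $\ell$ degenerates in exactly this way. By Kronecker's congruence it reduces to $(y_0^\ell-y_1)(y_0-y_1^\ell)$, whose derivative in $y_0$ vanishes when $y_1=y_0^\ell$.\\

We now prove Theorem~\ref{main}. We first show that $f$ is $\ell$-adically rational, and then treat the two cases separately.

\subsection{Proof of Theorem~\ref{main}: The congruences}

We keep the rings $\calR\subset\calE$ of Section~\ref{digits}. A bar denotes reduction modulo $\ell$. Let $\calH$ be the closure in $\calE$ of the ring of elements of $\calE$ that are algebraic over $\QX(x)$. It is a complete discrete valuation ring with uniformizer $\ell$, and it is stable under all $\sigma_n$. The extension $\FX_\ell((x))/\FX_\ell(x)$ is separable. So, by Hensel's lemma, the residue field of $\calH$ is the algebraic closure of $\FX_\ell(x)$ in $\FX_\ell((x))$.

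\begin{lemma}\label{frob}
The series $f$ lies in $\calH$ and is algebraically $p$-Mahler.
\end{lemma}

\begin{proof}
On $\FX_\ell((x))$ the operator $\sigma_p$ is the $p$-th power map. Hence $\bar Z$ solves the system $\bar P(x,U,U^p)=0$, where the power is taken componentwise. The Jacobian matrix of this system at $\bar Z$ is the reduction of $\partial P/\partial U$, which is invertible. So $\bar Z$ is algebraic over $\FX_\ell(x)$.

Suppose that $Z=Z'+\ell^jZ''$ with $Z'\in\calH^e$, $Z''\in\calE^e$ and $j\geq1$. Reducing (\ref{psys}) modulo $\ell^{j+1}$ gives
\[ A\,\bar Z''+B\,(\bar Z'')^p=R. \]
The entries of $A$, $B$ and $R$ are algebraic over $\FX_\ell(x)$, and $A$ is invertible. As before, $\bar Z''$ is algebraic. By induction and completeness, $Z\in\calH^e$.

A finite extension of the fraction field of $\calH$ inside that of $\calE$ has ramification index one and residue degree one. Since $\calH$ is complete, the extension is trivial. Thus $f\in\calH$.

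Finally, the separability of $Z$ implies that $Z$ is algebraic over $\QX(x,\sigma_pZ)$. Hence the $e+1$ series $f,\sigma_pf,\ldots,\sigma_p^ef$ are algebraic over $\QX(x,\sigma_p^eZ)$. They are therefore algebraically dependent over $\QX(x)$.
\end{proof}

\begin{lemma}\label{curve}
Let $E\subset\FX_\ell((x))$ be a finite extension of $\FX_\ell(x)$. If $E$ is stable under $\sigma_q$, or under the $q$-sections, then $E=\FX_\ell(x)$.
\end{lemma}

\begin{proof}
Let $E'$ be the field generated by $x$ and $\sigma_qE$. The elements $1,x,\ldots,x^{q-1}$ are linearly independent over $\FX_\ell((x^q))$. Hence $E'$ and $E$ have the same degree over $\FX_\ell(x)$. By hypothesis one of these fields contains the other. So they are equal, and $\sigma_qE\subset E$.

Write $q=\ell^aq'$ with $q'$ prime to $\ell$. Then $q'\geq2$. For $c\in E$, the element $\sigma_{q'}c$ is separable over $E$, and its $\ell^a$-th power $\sigma_qc$ lies in $E$. Thus $\sigma_{q'}E\subset E$.

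Let $X$ be the smooth projective curve with function field $E$, and let $g$ be its genus. It is geometrically connected, since $E\subset\FX_\ell((x))$. The operator $\sigma_{q'}$ defines a map $\psi:X\to X$ with $x\circ\psi=x^{q'}$. This map has degree $q'$, so it is separable. The set $T$ of geometric zeros and poles of $x$ satisfies $\psi^{-1}(T)=T$. The Riemann--Hurwitz formula gives
\[ 2g-2\geq q'(2g-2)+(q'-1)|T|. \]
Hence $g=0$ and $|T|=2$. So $x$ has only one zero on $X$, namely the place defined by the inclusion $E\subset\FX_\ell((x))$. This zero is simple. Thus $x$ has degree one on $X$.
\end{proof}

\begin{prop}\label{congr}
The series $f$ is $\ell$-adically rational.
\end{prop}

\begin{proof}
Write $\sigma=\sigma_q$. Let $\calA\subset\calE$ be the localization of $\ZX[x,Y]$ at the prime ideal of elements lying in $\ell\calE$. It is a Noetherian local ring that contains $f$ and $\ZX[x]_{(\ell)}$.

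In case A, the ring $\calA$ is stable under $\sigma$. We claim that in case D it is stable under the $q$-sections. The ring $\calE$ is free over $\sigma\calE$ with basis $1,x,\ldots,x^{q-1}$. Consider the subring $\calA'=\bigoplus_{r<q}x^r\sigma\calA$. If $a\in\calA'$ is a unit of $\calE$, then its norm lies in $\sigma\calA$ and is a unit of $\sigma\calE$. The norm is therefore a unit of $\sigma\calA$, and $a$ is a unit of $\calA'$. Applying this to $F_0(x,\sigma Y)$ shows that the components of $Y$ lie in $\calA'$. Applying it to the denominators of elements of $\calA$ then gives $\calA\subset\calA'$, as claimed.

For $j\geq0$ let $M_j\subset\FX_\ell((x))$ be the reduction of $\ell^{-j}(\calA\cap\ell^j\calE)$. The ideal $\calA\cap\ell^j\calE$ is finitely generated. So the field
\[ K_j=\FX_\ell(x,\bar Y,M_j) \]
is finitely generated. It is stable under $\sigma$ in case A, and under the $q$-sections in case D.

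Let $E$ be the algebraic closure of $\FX_\ell(x)$ in $K_j$. It is a finite extension of $\FX_\ell(x)$, and it has the same stability property as $K_j$. This is clear for $\sigma$. For the sections it follows from Christol's theorem, since arithmetic subsequences of $\ell$-automatic sequences are $\ell$-automatic (see \cite{AS}). By Lemma~\ref{curve}, $E=\FX_\ell(x)$.

Now suppose that $f\equiv g\pmod{\ell^j}$ with $g\in\ZX[x]_{(\ell)}$. This is trivially possible for $j=0$. The reduction of $(f-g)/\ell^j$ lies in $M_j$, and it is algebraic over $\FX_\ell(x)$ by Lemma~\ref{frob}. It therefore lies in $\FX_\ell(x)$. Lifting it, we obtain a congruence of the same kind modulo $\ell^{j+1}$. By induction, $f\in\calR$.
\end{proof}

\subsection{Proof of Theorem~\ref{main}: Cases D and A}

In case D, Lemma~\ref{elem} shows that $f$ is algebraically $q$-Mahler and that $R_v(f)\geq1$ for all $v$. By Lemma~\ref{frob} and Proposition~\ref{congr}, Theorem~\ref{lg} applies. Hence $f$ is rational.

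In case A the radii may be smaller than $1$, and we use the second case of Proposition~\ref{crit}. Write $\sigma=\sigma_q$. All the series $\sigma^if$ lie in $\QX[x,Y]$, so $f$ is algebraically $q$-Mahler. Proposition~\ref{growth} therefore applies to $f$.

Fix one of the two measures. For $a\in W$ put
\[ \lambda(a)=\limsup_j D_j(a)/j. \]
This is unchanged when $a$ is multiplied by $\ell$, so it extends to $W[1/\ell]$. By (\ref{rules}),
\[ \lambda(a+b),\ \lambda(ab)\le\max(\lambda(a),\lambda(b)),\qquad \lambda(\sigma a)=\chi(q)\lambda(a). \]
Moreover $\lambda$ vanishes on $\QX[x]$. If $a\neq0$ and $\lambda(a)$ is finite, then so is $\lambda(1/a)$. Indeed, we can write $a=\ell^c[u](1-b)$ with $b\in\ell W$ and $\|b_t\|\le Ct$ for all $t$. The digits of $\sum_r b^r$ then satisfy the same bound. By Proposition~\ref{growth}, $\lambda(f)$ is finite.

The field generated over $\QX(x)$ by all the $\sigma^if$ is a subfield of $\QX(x,Y)$, so it is finitely generated. It is thus the fraction field of $B=\QX[x,f,\ldots,\sigma^sf]$ for some $s$. By generic freeness \cite[Theorem~14.4]{Eis}, there is a nonzero $h\in B$ such that $\QX[x,Y,1/h]$ is free over $B[1/h]$, and hence faithfully flat. An element of this ring that lies in the fraction field of $B$ then lies in $B[1/h]$. Therefore $\sigma^if\in B[1/h]$ for every $i$.

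The function $\lambda$ is bounded on $B[1/h]$, since it is finite on a finite set of generators. So the numbers $\lambda(\sigma^if)=\chi(q)^i\lambda(f)$ are bounded, and $\lambda(f)=0$. This holds for both measures, which gives $\delta_j(f)=o(j)$. By Lemma~\ref{elem} and Proposition~\ref{crit}, $f$ is rational. This completes the proof of Theorem~\ref{main}.\hfill$\square$

\begin{thebibliography}{99}

\bibitem{AB}
B.~Adamczewski and J.~P.~Bell.
\newblock A problem about Mahler functions.
\newblock {\em Ann. Sc. Norm. Super. Pisa Cl. Sci. (5)}, 17:1301--1355, 2017.

\bibitem{ADHW}
B.~Adamczewski, T.~Dreyfus, C.~Hardouin, and M.~Wibmer.
\newblock Algebraic independence and linear difference equations.
\newblock {\em J. Eur. Math. Soc.}, 26, 2024. See also {\tt arXiv:2010.09266}.

\bibitem{AS}
J.-P.~Allouche and J.~Shallit.
\newblock {\em Automatic sequences}.
\newblock Cambridge University Press, Cambridge, 2003.

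\bibitem{Bell}
J.~P.~Bell.
\newblock A generalization of Cobham's theorem for regular sequences.
\newblock {\em S\'em. Lothar. Combin.}, 54A, Art.~B54Ap, 2005/07.

\bibitem{Bez}
J.-P.~B\'ezivin.
\newblock Sur une classe d'\'equations fonctionnelles non lin\'eaires.
\newblock {\em Funkcial. Ekvac.}, 37:263--271, 1994.

\bibitem{CC}
F.~Cherbonnier and P.~Colmez.
\newblock Repr\'esentations $p$-adiques surconvergentes.
\newblock {\em Invent. Math.}, 133:581--611, 1998.

\bibitem{Cob}
A.~Cobham.
\newblock On the base-dependence of sets of numbers recognizable by finite automata.
\newblock {\em Math. Systems Theory}, 3:186--192, 1969.

\bibitem{Dw}
B.~Dwork.
\newblock On the rationality of the zeta function of an algebraic variety.
\newblock {\em Amer. J. Math.}, 82:631--648, 1960.

\bibitem{Ed}
A.~Edrei.
\newblock Sums of deficiencies of meromorphic functions.
\newblock {\em J. Analyse Math.}, 14:79--107, 1965.

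\bibitem{Eis}
D.~Eisenbud.
\newblock {\em Commutative algebra with a view toward algebraic geometry}.
\newblock Springer-Verlag, New York, 1995.

\bibitem{Ked}
K.~S.~Kedlaya.
\newblock A $p$-adic local monodromy theorem.
\newblock {\em Ann. of Math. (2)}, 160:93--184, 2004.

\bibitem{Mah}
K.~Mahler.
\newblock Arithmetische Eigenschaften der L\"osungen einer Klasse von Funktionalgleichungen.
\newblock {\em Math. Ann.}, 101:342--366, 1929.

\bibitem{MNS}
A.~Medvedev, K.~D.~Nguyen, and T.~Scanlon.
\newblock Skew-invariant curves and the algebraic independence of Mahler functions.
\newblock {\tt arXiv:2203.05083}, 2022.

\bibitem{SS}
R.~Sch\"afke and M.~F.~Singer.
\newblock Consistent systems of linear differential and difference equations.
\newblock {\em J. Eur. Math. Soc.}, 21:2751--2792, 2019.

\bibitem{Za}
U.~Zannier.
\newblock On a functional equation relating a Laurent series $f(x)$ to $f(x^m)$.
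\newblock {\em Aequationes Math.}, 55:15--43, 1998.

\end{thebibliography}

\end{document}
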